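# The capacity of fast-fading MIMO networks without CSIT, to within O(log log SNR)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study single-hop Gaussian networks in which the fading is independent over time and known only at the receivers. The numbers of users and antennas, the link strengths and the demands are arbitrary. We characterize the generalized degrees of freedom (GDoF) region, and the capacity region to within O(log log SNR), in terms of the almost entropic cone. A Han–Kobayashi scheme with statistically dependent layers is always GDoF-optimal.

In two central cases the region is an explicit polytope. When all links have comparable strength, time sharing and receive zero-forcing are optimal for any number of users and any antenna configuration. For two- and three-user MIMO interference channels with arbitrary link strengths, ordinary Han–Kobayashi coding with power control is optimal. In general the entropic cone cannot be avoided: membership in the DoF region of a partially connected single-antenna Rayleigh interference channel is undecidable.

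## 1. Previous results

Zhu and Guo [1] asked how many degrees of freedom (DoF) a MIMO interference channel retains without channel state information at the transmitters (CSIT). They gave a two-user outer bound, as did [2, 3], and they proposed the GDoF region as a further problem. The best results I know of are the following.

* **Equal link strengths.** The two-user DoF region was completed in [4], and the two-user cognitive channel in [5]. For $K$ users, Vaze and Varanasi [3] solved two classes. In one, all transmitters have the same number of antennas and so do all receivers. In the other, each transmitter has at least as many antennas as its receiver. They also solved some classes of X and cognitive networks.
* **Unequal strengths.** Davoodi and Jafar introduced aligned image sets [6] to treat general fading densities ("finite precision CSIT"). The method gave the GDoF of two-user networks with single-antenna receivers [7] and the sum GDoF of *symmetric* MIMO interference channels [8, 9]. It also settled a regime of the three-user MISO broadcast channel [10].
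* **Partial connectivity.** Naderializadeh and Avestimehr [11] gave bounds that are tight for many small networks. Davoodi and Jafar [12] determined when every user can achieve DoF $1/2$.

These results treat particular network families. Here a single structural property of reliable codes, Lemma 2, gives a matching converse for every network in the model below.

The collision estimate in Lemma 1 follows the aligned-image method [6]. Its minimization over scales is analogous to the dimension profiles of Falconer and Howroyd [13] and, for linear schemes, to the matroid rank conditions of [14]. The achievability proof combines rate splitting [15] with joint source–channel decoding as in [16].

## 2. Model and new results

There are $M$ transmit antennas, partitioned among $J$ transmitters. Antenna $i$ belongs to transmitter $j(i)$. Receiver $k\in[K]$ has $N_k$ antennas and observes

$$Y_k(t)=G_k(t)\operatorname{diag}(\sqrt{\rho_{k1}},\dots,\sqrt{\rho_{kM}})\,X(t)+Z_k(t).$$

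The noise is i.i.d. $\mathcal{CN}(0,I)$. Every codeword has average power at most 1 on each antenna. The matrices $G_k(t)$ are i.i.d. over time and independent of the messages and noise. Receiver $k$ knows $G_k$, while the transmitters know only its law. We assume that, for some constant $c$,

$$\mathbb E\|G_k\|^2\le c,\qquad \Pr(\|G_kv\|\le\varepsilon)\le c\,\varepsilon^{2N_k}\quad\text{for all unit }v\text{ and all }\varepsilon>0.\tag{A}$$

The second condition holds whenever each column has a bounded conditional density given the other columns. Thus (A) covers Rayleigh and Rician fading with any nonsingular spatial correlation. It does not require isotropy, though it excludes some degenerate isotropic laws allowed in [1]. Block fading, feedback and relays are not considered.

The messages $W_m$ are independent and uniform. Each is demanded by a nonempty set of receivers. Except in Theorem 2, each is held by one transmitter. This includes interference, X, broadcast and cellular networks. In an *interference channel*, $J=K$ and transmitter $j$ has one message, intended for receiver $j$.

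Logarithms are binary. Let $P\ge16$ and $0\le\rho_{ki}\le P$, and put

$$\alpha_{ki}=\frac{\log\max(1,\rho_{ki})}{\log P}\in[0,1].$$

The *GDoF region* is the set of limits of $R(P)/\log P$ as $P\to\infty$, with $\alpha$ fixed and $R(P)$ achievable. When every $\alpha_{ki}$ is 0 or 1, it is the DoF region.

Two regions are *within $\Delta$* if the coordinatewise map $R\mapsto(R-\Delta)^+$ sends each into the other. Implied constants depend only on $c$ and the numbers of antennas, receivers and messages.

### The general region

A *layer* is a pair $(j,S)$ with $S\subsetneq[K]$. It is sent by transmitter $j$, treated as noise by the receivers in $S$, and decoded by all other receivers. Let $\Lambda_k=\{(j,S):k\notin S\}$. For a set $F$ of layers, let $F_j$ be its part at transmitter $j$. Write $\Lambda_{kj}=(\Lambda_k)_j$.

For $\sigma\in[0,1]^K$ define

$$\beta_{ki}=(\alpha_{ki}-\sigma_k)^+,\qquad p_{iS}=\max_{l\in S}\beta_{li},\qquad q_{iF}=\min_{S:\,(j(i),S)\in F}p_{iS},$$

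where $\max\emptyset=0$ and $\min\emptyset=\infty$. Here $P^{\sigma_k}$ is the interference power tolerated by receiver $k$, and $P^{-p_{iS}}$ is the resulting power of a layer on antenna $i$.

Let $\operatorname{Top}_N$ denote the sum of the $N$ largest entries of a vector, or of all entries if there are fewer than $N$. For $F\subseteq\Lambda_k$ put

$$\Phi_{k,F}(\sigma)=\operatorname{Top}_{N_k}\big((\beta_{ki}-q_{iF})^+:i\in[M]\big).$$

Consider finite-valued random variables indexed by the messages and layers of transmitter $j$, with the message variables mutually independent. Let $\Gamma_j$ be the closure of the set of positive multiples of their joint entropy functions. Write $h(A\mid B)=h(A\cup B)-h(B)$.

Define $\mathcal D(\alpha)$ as the set of $d\ge0$ for which there are $h_j\in\Gamma_j$ and a probability measure $\pi$ on $[0,1]^K$ such that

$$d_m\le h_j(m)-h_j(m\mid\Lambda_{kj})\qquad\text{if $j$ holds $m$ and $k$ demands it,}\tag{1}$$

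$$\sum_j h_j(F_j\mid\Lambda_{kj}\setminus F_j)\le\mathbb E_\pi\Phi_{k,F}\qquad\text{for all $k$ and }F\subseteq\Lambda_k.\tag{2}$$

**Theorem 1 (all networks).** *The GDoF region is $\mathcal D(\alpha)$. Uniformly in the link strengths, the capacity region is within $O(\log\log P)$ of $(\log P)\,\mathcal D(\alpha)$.*

For an interference channel, one may take the message variable to be the tuple of all its layers. Then (1) becomes $d_j\le h_j(\Lambda_{jj})$, and $h_j$ ranges over the usual *almost entropic cone*. This is the closure of the set of entropy functions, and it is a convex cone [17].

The optimization over $\pi$ is finite-dimensional. Each $\Phi_{k,F}$ is affine on the cells of a finite arrangement of hyperplanes $\sigma_l=\text{const}$ and $\sigma_l-\sigma_{l'}=\text{const}$. The constants are integer combinations of the $\alpha_{ki}$. Hence $\pi$ may be supported on the vertices of these cells in $[0,1]^K$.

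### Two explicit solutions

In the next theorem, message $m$ is available at an arbitrary nonempty set $A_m$ of transmit antennas. This allows any pattern of cognition or message sharing.

Call a nonnegative integer vector $x$ a *stream pattern* if both of the following hold:

* there are pairwise disjoint subsets of the $A_m$ with sizes $x_m$;
* $\sum_m x_m\le N_k$ for every receiver $k$ that demands some message with $x_m>0$.

**Theorem 2 (equal strengths).** *Suppose all $\rho_{ki}=P$. The DoF region is the convex hull of the stream patterns. The capacity region is within $O(\log\log P)$ of $\log P$ times this polytope.*

Fixed path losses can be absorbed into $G_k$. For the $K$-user MIMO interference channel with $M_j$ antennas at transmitter $j$, the DoF region is therefore

$$\operatorname{conv}\Big\{x\in\mathbb Z^K:\ 0\le x_j\le M_j\text{ for all }j,\quad \sum_jx_j\le N_k\text{ whenever }x_k>0\Big\}.$$

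For an interference channel, let $\mathcal D_{\rm HK}(\alpha)$ be the set of $d\ge0$ for which some $\pi$ and some $r_{j,S}\ge0$ satisfy

$$d_j\le\sum_{S\not\ni j}r_{j,S},\qquad\sum_{(j,S)\in F}r_{j,S}\le\mathbb E_\pi\Phi_{k,F}\quad\text{for all $k$ and }F\subseteq\Lambda_k.\tag{3}$$

This polytope is the case of independent layers. It describes Gaussian Han–Kobayashi rate splitting with time-varying power control.

**Theorem 3 (two or three users).** *For every two- or three-user MIMO interference channel, with arbitrary antenna numbers and link strengths, $\mathcal D(\alpha)=\mathcal D_{\rm HK}(\alpha)$. The same holds for any number of users if each transmitter has links with $\alpha_{ki}>0$ to at most two unintended receivers.*

The two-user case answers the GDoF question of [1] for fading satisfying (A).

### No decidable description exists in general

**Theorem 4.** *No algorithm decides the following problem. Given a single-antenna interference channel with i.i.d. Rayleigh fading and $\rho_{ki}\in\{0,P\}$, and a rational vector $d$, does $d$ belong to the DoF region?*

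Membership in $\mathcal D_{\rm HK}$ is a linear program. Consequently, dependent layers achieve strictly more DoF than Han–Kobayashi coding on some of these channels.

## 3. The structure of reliable codes

Fix $P$ and a code of length $n$. Take $n$ large and the error probability small enough that all Fano remainders are at most $n$. Let $W$ be the tuple of all messages and put

$$\nu=n\log\log P,\qquad L=\lfloor\tfrac12\log P\rfloor,\qquad a_{ki}=\lfloor\tfrac12\alpha_{ki}\log P\rfloor.$$

For an array $b$ of nonnegative integer *depths*, let

$$[X]_b=\big(\lfloor2^{b(i,t)}X_i(t)\rfloor\big)_{i,t},$$

where real and imaginary parts are rounded separately. Write $|b|$ for the sum of the entries of a nonnegative array. We use two elementary facts.

* Given $[X]_{b'}$, the array $[X]_b$ has at most $4^{|(b-b')^+|}$ possible values.
* A random vector with $O(n)$ integer coordinates and mean squared norm $O(n)$ has entropy $O(n)$. In particular, $H([X]_0)=O(n)$.

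A *floor* is a vector $s\in\{0,\dots,L\}^n$, which may be a function of $W$. Its entropy is $O(\nu)$, so conditioning on it changes any discrete entropy by $O(\nu)$. The part of the input above floor $s$ at receiver $k$ is

$$Q_k(s)=[X]_b,\qquad b(i,t)=(a_{ki}-s(t))^+.$$

Lemmas 1 and 2 make no assumption about which antennas know which messages.

**Lemma 1.** *Fix a receiver and omit its index.*

*(a) Every floor $s$ satisfies*
$$I(W;Y\mid G)\le H(Q(s)\mid s)+2N\,\mathbb E|s|+O(\nu).$$

*(b) For every tuple $W'$ of messages, some floor $s$ satisfies*
$$I(W;Y\mid W',G)\ge H(Q(s)\mid s,W')+2N\,\mathbb E|s|-O(\nu).$$

*Proof.* (a) The pair $(s,Q(s))$ determines each $\sqrt{\rho_i}X_i(t)$ up to an error $O(2^{s(t)})$. Subtract the resulting estimate from $Y$. The Gaussian maximum-entropy bound gives

$$I(W;Y\mid G,s,Q(s))\le\sum_tN\,\mathbb E\log\big(1+O(4^{s(t)})\big)\le2N\,\mathbb E|s|+O(n).$$

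Adding $H(s,Q(s))$ proves (a).

(b) Let $V=Q(0)$. Let $\Theta$ be diagonal with entries $\max(1,\sqrt{\rho_i})\,2^{-a_i}\in[1,2)$, and set $U(t)=\lfloor G(t)\Theta V(t)\rfloor$.

Since $|\sqrt{\rho_i}X_i(t)-\Theta_{ii}V_i(t)|\le|X_i(t)|+3$, we have $\mathbb E\|Y-U\|^2=O(n)$. Thus $H(U\mid Y)\le H(U-\lfloor Y\rfloor)=O(n)$. As $U$ is a function of $(W,G)$,

$$I(W;Y\mid W',G)\ge H(U\mid W',[X]_0,G)-O(n).\tag{4}$$

Condition on a value of $(W',[X]_0)$, and let $p$ be the conditional law of $V$. Any two points of its support differ by less than $2^L$ in each real coordinate.

For a deterministic floor $s$, partition the values $v$ into cells indexed by $(\lfloor2^{-s(t)}v(t)\rfloor)_t$. Let $p_s(v)$ be the mass of the cell containing $v$. Let $\tilde p_s(v)$ be the total mass of the $9^{Mn}$ cells whose indices differ from it by at most 1 in every real coordinate. Each cell is counted in $9^{Mn}$ such neighborhoods, so

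$$\mathbb E\frac{\tilde p_s(V)}{p_s(V)}\le9^{Mn}.\tag{5}$$

For $v,v'$ in the support, let $s(t)$ be the least nonnegative integer such that every real coordinate of $v(t)-v'(t)$ has magnitude less than $2^{s(t)}$. Then $v'$ is counted in $\tilde p_s(v)$.

If $v$ and $v'$ produce the same $U(t)$, then $\|G(t)\Theta(v(t)-v'(t))\|\le\sqrt{2N}$. By (A), this event has probability at most $C4^{-Ns(t)}$ for a constant $C\ge1$. Independence over time therefore gives

$$\begin{aligned}\mathbb E_G\,p\{v':v'\text{ and }v\text{ produce the same }U\}
&\le C^n\sum_s\tilde p_s(v)4^{-N|s|}\\
&\le C^n\max_s\big[p_s(v)4^{-N|s|}\big]\sum_s\frac{\tilde p_s(v)}{p_s(v)}.\end{aligned}$$

Let $s^*(v)$ attain the maximum. Apply Jensen's inequality first over $G$. Then apply it to the last sum over $V$, using (5). This yields

$$H(U\mid G)\ge\mathbb E\big[-\log p_{s^*(V)}(V)\big]+2N\,\mathbb E|s^*(V)|-n\log\big(C\,9^M(L+1)\big).$$

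For each fixed $s$, the cell masses form a probability distribution. Gibbs' inequality, applied conditionally on $s^*$, shows that the first expectation is at least the entropy of the selected cell given $s^*$. Together with $s^*$ and the fixed value of $[X]_0$, that cell determines $Q(s^*)$.

Average over $(W',[X]_0)$ and remove the conditioning on $[X]_0$ at a cost of $O(n)$. Now (4) gives (b). ∎

Let $W^k$ be the tuple of messages demanded by receiver $k$.

**Lemma 2 (floor lemma).** *There are floors $s_1,\dots,s_K$ with the following property. Put $T=(s_1,\dots,s_K)$, so that $H(T)=O(\nu)$. For every $k$ and every floor $s$ determined by $T$,*

$$H\big(W^k,Q_k(s_k)\mid Q_k(s),T\big)\le2N_k\,\mathbb E|(s-s_k)^+|+O(\nu).\tag{6}$$

Thus each receiver has a floor above which the input essentially determines its messages. Everything above that floor, including interference, obeys the bounds needed for joint decoding.

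*Proof.* Take $s_k$ from Lemma 1(b) with $W'=W^k$. Fano's inequality gives

$$H(W^k)\le I(W;Y_k\mid G_k)-I(W;Y_k\mid W^k,G_k)+O(n).$$

Apply both parts of Lemma 1 and condition on $T$:

$$H(W^k,Q_k(s_k)\mid T)\le H(Q_k(s)\mid T)+2N_k\,\mathbb E(|s|-|s_k|)+O(\nu).$$

If $s\ge s_k$, then $(Q_k(s_k),T)$ determines $Q_k(s)$, and (6) follows. For general $s$, apply this case to $\max(s,s_k)$. The array $Q_k(\max(s,s_k))$ is determined by $(Q_k(s),T)$. ∎

Now suppose each message is held by one transmitter. Write $X_{[j]}$ for the signal of transmitter $j$, and put

$$b_k(i,t)=(a_{ki}-s_k(t))^+,\qquad V_{kj}=[X_{[j]}]_{b_k}.$$

**Lemma 3.** *(a) If $j$ holds $m$ and $k$ demands it, then $H(W_m\mid V_{kj},T)=O(\nu)$.*

*(b) For every depth array $b'\le b_k$ determined by $T$,*

$$\sum_jH\big(V_{kj}\mid[X_{[j]}]_{b'},T\big)\le2\,\mathbb E\sum_t\operatorname{Top}_{N_k}\big(b_k(\cdot,t)-b'(\cdot,t)\big)+O(\nu).$$

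*Proof.* Let $W_{[j]}$ be the messages of $j$, and $W_{[-j]}$ the others. They are independent, so $I(W_{[j]};W_{[-j]}\mid T)\le H(T)$. If $A$ and $B$ are functions of $(W_{[j]},T)$, it follows that

$$H(A\mid B,T)\le H(A\mid B,W_{[-j]},T)+H(T).\tag{7}$$

Part (a) follows from (7) and from (6) with $s=s_k$.

By (7) and the chain rule, the left side of (b) is at most $H(Q_k(s_k)\mid[X]_{b'},T)+O(\nu)$.

Put $y=b_k-b'$. Let $\theta(t)$ be the $N_k$-th largest entry of $y(\cdot,t)$, or zero if $N_k>M$. Since $\theta\le L-s_k$, the vector $s=s_k+\theta$ is a floor. By (6) and counting,

$$\begin{aligned}H(Q_k(s_k)\mid[X]_{b'},T)&\le H(Q_k(s_k)\mid Q_k(s),T)+H(Q_k(s)\mid[X]_{b'},T)\\
&\le2\,\mathbb E\sum_t\Big(N_k\theta(t)+\sum_i(y(i,t)-\theta(t))^+\Big)+O(\nu).\end{aligned}$$

The expression in parentheses equals $\operatorname{Top}_{N_k}(y(\cdot,t))$. ∎

## 4. Proof of Theorem 1

Let $\mathcal D_\delta$ be defined like $\mathcal D(\alpha)$, with $\delta$ added to the right sides of (1) and (2).

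### Converse

We show that every achievable $R$ satisfies

$$R/\log P\in\mathcal D_\delta,\qquad\delta=O(\log\log P/\log P).\tag{8}$$

Take a reliable code and its floors. Use $W_m$ as the variable for message $m$. For layer $(j,S)$ use

$$\xi_{j,S}=\Big(T,\ [X_{[j]}]_{\min_{l\notin S}b_l}\Big).$$

Let $h_j$ be the entropy function of these variables at transmitter $j$, divided by $n\log P$. Let $\pi$ be the law of $\sigma=(2s_k(t)/\log P)_k$ at a uniformly random time $t$. At each time,

$$|2b_k(i,t)-\beta_{ki}(\sigma)\log P|\le2.\tag{9}$$

The layer variables in $\Lambda_{kj}$ are jointly equivalent to $(T,V_{kj})$. Indeed, all of them are functions of this pair, and the layer with $S=[K]\setminus\{k\}$ equals it. Lemma 3(a) therefore gives (1) up to $\delta$.

For (2), fix $F\subseteq\Lambda_k$ and define

$$q(i,t)=\min_{S:\,(j(i),S)\in F}\ \max_{l\in S}b_l(i,t),\qquad b'=\min(b_k,q).\tag{10}$$

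We claim that $T$, $[X_{[j]}]_0$ and the layers in $\Lambda_{kj}\setminus F_j$ determine $[X_{[j]}]_{b'}$.

Consider an antenna $i$ of $j$ and a time $t$ with $b'(i,t)\ge1$. Put

$$S=\{l:b_l(i,t)<b'(i,t)\}.$$

Then $k\notin S$. Also $\max_{l\in S}b_l(i,t)<b'(i,t)\le q(i,t)$, so $(j,S)\notin F$. Finally, $\xi_{j,S}$ records $X_i(t)$ to depth $\min_{l\notin S}b_l(i,t)\ge b'(i,t)$. This proves the claim.

Consequently,

$$(n\log P)\,h_j(F_j\mid\Lambda_{kj}\setminus F_j)\le H(V_{kj}\mid[X_{[j]}]_{b'},T)+O(\nu).$$

Sum over $j$ and apply Lemma 3(b). Since $b_k-b'=(b_k-q)^+$, (9) bounds the sum by $(n\log P)\,\mathbb E_\pi\Phi_{k,F}+O(\nu)$. This proves (8).

### Achievability

We first record a consequence of (A). If $G_B$ consists of at most $N=N_k$ columns of $G_k$, its least singular value satisfies

$$\mathbb E\log s_{\min}(G_B)\ge-O(1).\tag{11}$$

To see this, take an $(\varepsilon/z)$-net of the unit sphere of $\mathbb C^B$, with $O((z/\varepsilon)^{2N-1})$ points. If $\|G_k\|\le z$ and $s_{\min}(G_B)\le\varepsilon$, some net point has image of norm at most $2\varepsilon$. Hence

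$$\Pr(s_{\min}(G_B)\le\varepsilon)=O(z^{2N-1}\varepsilon+z^{-2}).$$

Taking $z=\varepsilon^{-1/(2N+1)}$ gives a polynomial tail bound, which implies (11).

We now show that, for every $\delta>0$ and $d\in\mathcal D_\delta$, the rates

$$R_m=\big(d_m\log P-O(1+\delta\log P)\big)^+\tag{12}$$

are achievable. After doubling $\delta$, we may assume that $\pi$ is finitely supported and that $h_j=\lambda_jH(\cdot)$ for actual finite-valued variables.

**Inner code.** Choose a schedule $\sigma(1),\dots,\sigma(n)$ whose empirical law tends to $\pi$. Independently of the other transmitters, transmitter $j$ draws $\lfloor n\lambda_j\log P\rfloor$ i.i.d. copies of its variables. Call the resulting sequences $\omega_m$ and $\xi_{j,S}$. Their entropy function is $(n\log P)h_j+o(n)$.

For each layer and each possible value of its sequence, draw an independent Gaussian codeword. Its entries are independent, with variance $\kappa P^{-p_{iS}(\sigma(t))}$ on antenna $i$ at time $t$, where $\kappa=2^{-K-1}$. Each transmitter sends the sum of the codewords selected by its layer sequences. Denote the codebooks by $\mathcal C$.

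**Mutual informations.** At receiver $k$, treat the layers outside $\Lambda_k$ as noise. Over the random codebook they are Gaussian, and their total strength from each antenna is at most $P^{\sigma_k}$. The total noise covariance is thus at most $P^{\sigma_k}(1+\|G_k\|^2)I$.

For $F\subseteq\Lambda_k$, consider the mutual information between the Gaussian symbols of $F$ and the output, given $G_k$ and the symbols of $\Lambda_k\setminus F$. Let $I_F$ be its average under $\pi$.

For each $\sigma$, retain the at most $N_k$ antennas that contribute positive terms to $\Phi_{k,F}(\sigma)$. On each such antenna, the layers in $F$ have strength at least $\kappa P^{\sigma_k+\beta_{ki}-q_{iF}}$. The Gaussian log-determinant formula and (11) give

$$I_F\ge(\log P)\,\mathbb E_\pi\Phi_{k,F}-O(1).$$

Hence some $\Delta=O(1+\delta\log P)$ satisfies

$$(\log P)\sum_jh_j(F_j\mid\Lambda_{kj}\setminus F_j)<I_F+\Delta\quad\text{for all nonempty }F\subseteq\Lambda_k.\tag{13}$$

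**Residual uncertainty.** For the analysis only, give receiver $k$ a random hash of $\xi_{\Lambda_k}$ with $\lceil n\Delta\rceil$ bits. Let it search for a tuple of layer sequences that meets three conditions:

* the tuple is jointly typical;
* it has the given hash;
* for every $F$, its codewords have conditional information density above $n(I_F-\varepsilon)$.

The true tuple passes with probability tending to one. A tuple that differs from it exactly on $F$ has independent codewords on $F$, and so passes with probability at most $2^{-n(I_F+\Delta-\varepsilon)}$. The number of typical tuples of this kind has exponent at most the left side of (13), plus an arbitrarily small slack. The union bound shows that decoding succeeds.

By Fano's inequality, $H(\xi_{\Lambda_k}\mid Y_k,G_k,\mathcal C)\le n\Delta+o(n)$. Therefore, with no hash supplied, each message $m$ demanded by $k$ satisfies

$$\begin{aligned}I(\omega_m;Y_k,G_k,\mathcal C)&\ge I(\omega_m;\xi_{\Lambda_k})-n\Delta-o(n)\\&\ge n\big(d_m\log P-O(1+\delta\log P)\big).\end{aligned}\tag{14}$$

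**Outer code.** Fix a large $n$ and repeat this block with independent codebooks. Encode each message by an independent random code with letters distributed as $\omega_m$. This gives the correct joint law because the message variables are independent. In each block, a transmitter samples its layers conditionally on its message letters.

Each receiver decodes each demanded message, treating the others as noise. Single-user random coding achieves the rates (14) simultaneously. The mean power per antenna is at most $1/2$, so the power constraint fails with vanishing probability. In that event the transmitter sends zero. Fixing the randomness gives a deterministic code and proves (12).

### Conclusion

Fix $\alpha$ and let $P\to\infty$ in (8). The functions $h_j$ constructed there are bounded: (2) with $F=\Lambda_k$ bounds the layer entropies, and Lemma 3(a) then bounds the message entropies. By compactness, every limit point of $R(P)/\log P$ lies in $\mathcal D(\alpha)$.

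Conversely, (12) with $\delta=1/\log P$ achieves $(d\log P-O(1))^+$ for every $d\in\mathcal D(\alpha)$. So $\mathcal D(\alpha)$ is the GDoF region.

Letting $P\to\infty$ in (12) with $\delta$ fixed now shows that $d\in\mathcal D_\delta$ implies $(d-O(\delta))^+\in\mathcal D(\alpha)$. The constant is independent of $\alpha$. Together with (8), this proves the finite-$P$ statement. ∎

## 5. Proof of Theorem 2

For a stream pattern, send independent streams from the assigned antennas. Every receiver that demands an active message has enough antennas to zero-force all streams. By (11), each stream carries rate $\log P-O(1)$. Time sharing gives the convex hull.

For the converse, order the receivers so that $N_1\le\dots\le N_K$. Let $\mathcal M_k$ be the set of messages demanded by none of the receivers $1,\dots,k-1$. For a set $B$ of messages, put

$$f_k(B)=\min\Big(N_k,\ \Big|\bigcup_{m\in B\cap\mathcal M_k}A_m\Big|\Big).$$

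All the maps $Q_k$ coincide, so write $Q$ for them. Take the floors of Lemma 2 and define

$$u_0\equiv L,\qquad u_k=\min(s_1,\dots,s_k),\qquad\tau_k=\frac{2\,\mathbb E|u_{k-1}-u_k|}{n\log P}.$$

Then $\sum_k\tau_k\le1$. By (6), $H(W\mid Q(u_K),T)=O(\nu)$. Also $Q(u_0)=[X]_0$. Since the messages are independent, the chain rule gives

$$H(W_B)\le\sum_kH\big(Q(u_k)\mid Q(u_{k-1}),W_{B^c},T\big)+O(\nu).\tag{15}$$

We bound the $k$-th term in two ways.

First, $Q(u_{k-1})$, $Q(s_k)$ and $T$ determine $Q(u_k)$. Applying (6) with $s=u_{k-1}$ bounds the term by $N_k\tau_k\,n\log P+O(\nu)$.

Second, (6) shows that $(Q(u_{k-1}),T)$ determines the messages outside $\mathcal M_k$ up to entropy $O(\nu)$. Given those messages and $W_{B^c}$, only the antennas in $\bigcup_{m\in B\cap\mathcal M_k}A_m$ remain unknown. Each contributes at most $\tau_k\,n\log P$ bits.

Thus, for every $B$,

$$\sum_{m\in B}R_m\le(\log P)\sum_k\tau_kf_k(B)+O(\log\log P).\tag{16}$$

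Each $f_k$ is integer-valued, nondecreasing and submodular, and $f_k(\emptyset)=0$. Let

$$\mathcal P(f)=\Big\{x\ge0:\sum_{m\in B}x_m\le f(B)\text{ for all }B\Big\}.$$

Standard polymatroid theorems [18, Ch. 44] state that $\mathcal P(\sum_k\tau_kf_k)=\sum_k\tau_k\mathcal P(f_k)$ and that each $\mathcal P(f_k)$ has integer vertices.

Every integer point of $\mathcal P(f_k)$ is a stream pattern. Hall's theorem supplies the disjoint antenna sets. The total number of streams is at most $N_k$, and every receiver demanding an active message has index at least $k$.

By (16), $(R-O(\log\log P))^+/\log P$ therefore lies in the convex hull of the stream patterns. ∎

## 6. Proof of Theorem 3

Independent layers give $\mathcal D_{\rm HK}\subseteq\mathcal D$. For the reverse inclusion, take a reliable code, its floors, and the measure $\pi$ used in Section 4.

Fix transmitter $j$. Let $k,l$ be the unintended receivers to which it has links of positive exponent, and put $U=V_{kj}$ and $U'=V_{lj}$. Assign rates to four layers as follows, and rate zero to all others. The last column is the integer version of $p_{iS}$.

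| Layer | Decoded by | $(n\log P)\,r$ | Power back-off in depth units |
|---|---|---|---|
| 1 | $j,k,l$ | $I(U;U'\mid T)$ | $0$ |
| 2 | $j,k$ | $H(U\mid U',T)$ | $b_l$ |
| 3 | $j,l$ | $H(U'\mid U,T)$ | $b_k$ |
| 4 | $j$ | $H(W_j\mid U,U',T)$ | $\max(b_k,b_l)$ |

The four entries sum to $H(W_j\mid T)=H(W_j)-O(\nu)$. If there are fewer than two such receivers, use fictitious ones with depth zero. Then discard the layers they would decode, which carry only $O(n)$ bits.

Fix a receiver $v$ and $F\subseteq\Lambda_v$. It suffices to consider sets $F$ of listed layers, since adding other layers can only increase $\Phi_{v,F}$. Define $q$ by (10). We claim that, whenever $F_j$ is nonempty,

$$(n\log P)\sum_{(j,S)\in F_j}r_{j,S}\le H(V_{vj}\mid[X_{[j]}]_q,T)+O(\nu).\tag{17}$$

If $v=k$, only layers 1 and 2 can occur. When layer 1 occurs, $q=0$ and the left side is at most $H(U\mid T)$. Otherwise $q=b_l$ and it equals $H(U\mid U',T)$. Both cases give (17). The case $v=l$ is symmetric.

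If $v=j$, Lemma 3(a) reduces (17) to the same inequality with $W_j$ in place of $V_{jj}$. There are four cases.

* Layer 1 occurs. Then $q=0$, and the sum is at most $H(W_j\mid T)$.
* Layers 2 and 3 occur, but layer 1 does not. Then $q=\min(b_k,b_l)$, and the sum is at most $H(W_j\mid T)-I(U;U'\mid T)$. Given $T$, the array $[X_{[j]}]_q$ is a function of each of $U$ and $U'$. Its conditional entropy is therefore at most $I(U;U'\mid T)$, which gives the bound.
* Exactly one of layers 2 and 3 occurs, and layer 1 does not. For layer 2, $q=b_l$ and the sum is at most $H(W_j\mid U',T)$. Layer 3 is symmetric.
* Only layer 4 occurs. Its entry is exactly $H(W_j\mid[X_{[j]}]_q,T)$.

This proves (17). Replacing $q$ by $\min(q,b_v)$ can only increase its right side. Sum over $j$, then apply Lemma 3(b) and (9). This gives (3) up to $O(\log\log P/\log P)$. Letting $P\to\infty$ and using compactness completes the proof. ∎

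## 7. Proof of Theorem 4

Yashfe [19] proved that no algorithm decides whether the rank function of a given finite matroid is almost entropic. We reduce this problem to DoF membership.

Take a matroid on $E$, with $w=|E|\ge2$ and rank $r\ge1$. The omitted cases are trivial. Create the users below. Every receiver hears its own transmitter and those listed. All other links are absent.

| User | Target DoF | Other transmitters heard |
|---|---|---|
| source $0$ | $r/w$ | none |
| marker $e$, for $e\in E$ | $1/w$ | all other markers |
| twin $e$, for $e\in E$ | $1/w$ | none |
| test $(C,v)$, for each circuit $C$ and $v\in C$ | $1/w$ | the source and the markers outside $C$ |
| guard $e$, for $e\in E$ | $1-1/w$ | all users of type $e$ |

The users of *type $e$* are marker $e$, twin $e$, and the tests $(C,e)$. We prove that the target vector $d$ is in the DoF region if and only if the matroid is almost entropic.

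### An almost entropic matroid gives a code

Choose variables $(\xi_e)_{e\in E}$ whose joint entropies are within $\varepsilon$ of the ranks. The source uses a random codebook of $2^{\ell(r-2\varepsilon)}$ i.i.d. sequences $\xi_E^\ell$. With probability tending to one, the selected sequence identifies the message.

Use $w$ phases of equal length. In phase $e$, the source sends a description of $\xi_e^\ell$ using $\ell(1+2\varepsilon)$ bits. The users of type $e$, and all guards except guard $e$, send their own data. Everyone uses single-user codes of rate $\log P-O(1)$.

In a final phase, the source alone sends $3\varepsilon\ell$ Slepian–Wolf bits for each test $(C,v)$. These suffice to recover $\xi_v^\ell$ from $\xi_{C\setminus\{v\}}^\ell$, because $H(\xi_v\mid\xi_{C\setminus\{v\}})\le2\varepsilon$.

The source, marker, twin and guard receivers have no interference in the phases they use. Test $(C,v)$ hears only the source in the phases of $C\setminus\{v\}$ and in the final phase. It recovers $\xi_v^\ell$, cancels the source in phase $v$, and decodes its own message.

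Let $\ell\to\infty$, then $P\to\infty$, and then $\varepsilon\to0$. Since the DoF region is closed, it contains $d$.

### A code gives an almost entropic matroid

Take reliable codes with $P\to\infty$ whose normalized rates tend to $d$. Write $\approx$ and $\lesssim$ for relations that hold up to $o(1)$.

Identify a floor $s$ with the subset $\{(t,z):z\le s(t)\}$ of $\Omega=[n]\times[L]$. All sets below are determined by $T$. Put

$$\mu(A)=\frac{\mathbb E\,\#A}{nL},\qquad\eta_j(s)=\frac{H([X_j]_{L-s}\mid T)}{2nL}.$$

The function $\eta_j$ is nonincreasing. The elementary quantization facts give

$$\eta_j(\Omega)\approx0,\qquad\eta_j(s\cap s')\le\eta_j(s)+\eta_j(s'),\qquad\eta_j(s)\le\eta_j(s')+\mu(s'\setminus s).\tag{18}$$

The two parts of Lemma 3 give

$$\eta_k(s_k)\approx\eta_k(\emptyset)\approx d_k,\tag{19}$$

$$\sum_{j\text{ heard by }k}\big(\eta_j(s_k)-\eta_j(s)\big)\lesssim\mu(s\setminus s_k)\qquad\text{for every floor }s\supseteq s_k.\tag{20}$$

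**Step 1: each guard localizes its type.** Let $g_e$ be the floor of guard $e$, and put $x=1/w-\mu(g_e)$. Taking $s=\Omega$ in (20) gives

$$\sum_{j\text{ of type }e}\eta_j(g_e)\lesssim x.$$

Each summand is nonnegative and, by (18) and (19), is $\gtrsim x$. There are at least two summands. Hence $\mu(g_e)\approx1/w$, and $\eta_j(g_e)\approx0$ for every user $j$ of type $e$.

For such a user and any floor $s$, it follows that

$$\eta_j(s)\approx\mu(g_e\setminus s).\tag{21}$$

The upper bound is the last inequality of (18). For the lower bound,

$$\eta_j(s)\gtrsim\eta_j(s\cap g_e)\gtrsim1/w-\mu(s\cap g_e).$$

Combining (19) and (21) gives

$$\mu(g_e\cap s_j)\approx0\quad\text{for every user $j$ of type $e$.}\tag{22}$$

**Step 2: the markers partition time.** Let $k$ be marker $e$. Apply (20) with $s=s_k\cup g_e$, and use (21):

$$\sum_{f\in E}\mu\big((g_f\cap g_e)\setminus s_k\big)\lesssim\mu(g_e\setminus s_k).$$

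The term $f=e$ already equals the right side. With (22), this gives $\mu(g_e\cap g_f)\approx0$ for $f\ne e$.

Assign each time $t$ to an element $e$ that maximizes $g_e(t)$. Let $z_e$ be the floor equal to $L$ at the times assigned to $e$ and zero elsewhere. The sets $z_e$ partition $\Omega$, and

$$g_e\setminus z_e\subseteq\bigcup_{f\ne e}(g_e\cap g_f).$$

So each $\mu(z_e)\gtrsim1/w$, while their sum is 1. Hence $\mu(z_e\mathbin\triangle g_e)\approx0$, and (21) and (22) also hold with $z_e$ in place of $g_e$.

Let $\zeta_e$ be the part of the quantized source signal $[X_0]_L$ at the times assigned to $e$. Define

$$\varphi(A)=\frac{w\,H(\zeta_A\mid T)}{2nL}\qquad(A\subseteq E).$$

Then $\varphi(\{e\})\lesssim1$ and $\varphi(E)\approx r$.

**Step 3: the tests enforce the circuits.** Let $k$ be test $(C,v)$ and put $B=C\setminus\{v\}$. Apply (20) with

$$s=s_k\cup\bigcup_{e\notin B}z_e.$$

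By (21), the test's own transmitter and the markers it hears contribute

$$\sum_{e\notin B}\mu(z_e\setminus s_k)+o(1)=\mu(s\setminus s_k)+o(1).$$

This exhausts the right side of (20), so $\eta_0(s_k)\approx\eta_0(s)$.

Now $[X_0]_{L-s}$ is determined by $\zeta_B$, $[X_0]_0$ and $T$. Therefore

$$H([X_0]_{L-s_k}\mid\zeta_B,T)=o(nL).$$

By counting and (22),

$$H(\zeta_v\mid[X_0]_{L-s_k},T)\le2nL\,\mu(z_v\cap s_k)=o(nL).$$

Together these give $\varphi(v\mid C\setminus\{v\})\approx0$.

**Step 4: identify the limit.** Each $\varphi$ is a nonnegative combination of entropy functions, so it is almost entropic. Take a subsequential limit $\varphi_\infty$, which is also almost entropic.

Let $I$ be a maximal independent subset of $A\subseteq E$. Step 3, applied to the circuits formed by $I$ and the elements of $A\setminus I$, gives

$$\varphi_\infty(A)=\varphi_\infty(I)\le|I|.$$

Extend $I$ to a basis $I'$ of the matroid. Then

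$$r=\varphi_\infty(E)=\varphi_\infty(I')\le\varphi_\infty(I)+r-|I|.$$

Hence $\varphi_\infty(A)=|I|$. So $\varphi_\infty$ is the rank function, and the matroid is almost entropic.

The network and the target vector are computable from the matroid. Yashfe's theorem completes the proof. ∎
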